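\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumitem, microtype}
\usepackage{hyperref}

\title{Cooperative colorings of bipartite and of multipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cb}{\mathcal{B}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\maketitle

\begin{abstract}
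Graphs $G_1,\dots,G_m$ with a common vertex set have a cooperative coloring if this set is a union of $m$ sets, the $j$th of which is independent in $G_j$. Let $m_{\cg}(d)$ be the least number of graphs of maximum degree at most $d$ from a class $\cg$ that guarantees such a coloring. For the class $\cb$ of bipartite graphs, Aharoni, Berger, Chudnovsky, Havet and Jiang showed that $\Omega(\log d)\le m_\cb(d)\le O(d/\log d)$. We prove that $m_\cb(d)=\Theta(\log^2 d)$. More generally, for the class $\cb_r$ of $r$-partite graphs we prove that $m_{\cb_r}(d)=\Theta(r\log^2(2d/r))$, uniformly over the whole range $2\le r\le d$.
\end{abstract}

\section{Introduction}

All graphs in this paper are finite and simple. Let $(G_1,\dots,G_m)$ be a system of graphs that share a vertex set $V$. A \emph{cooperative coloring} of the system is a cover of $V$ by sets $I_1,\dots,I_m$, where each $I_j$ spans no edge of $G_j$. Thus every color has its own graph of conflicts, and ordinary coloring is the case $G_1=\dots=G_m$.

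Suppose that all the graphs have maximum degree at most $d$, where $d\ge2$. Then $d+1$ of them may fail to have a cooperative coloring \cite{AHHS}. On the other hand, $2d$ graphs are enough by a theorem of Haxell \cite{Hax}, and $d+o(d)$ are enough by a theorem of Loh and Sudakov \cite{LS}. Far fewer may be needed when the graphs have some structure.

\begin{definition}
Let $\cg$ be a class of graphs. We write $m_\cg(d)$ for the least $m$ such that a cooperative coloring exists for every system of $m$ graphs in $\cg$ with a common vertex set and with maximum degree at most $d$.
\end{definition}

Our starting point is the following result.

\begin{theorem}[Aharoni, Berger, Chudnovsky, Havet and Jiang \cite{ABCHJ}]\label{old}
The class $\ct$ of trees and the class $\cb$ of bipartite graphs satisfy, for $d\ge2$,
\[
\log_2\log_2 d\le m_\ct(d)\le(1+o(1))\log_{4/3}d,\qquad
\log_2 d\le m_\cb(d)\le(1+o(1))\frac{2d}{\ln d}.
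\]
\end{theorem}

Bradshaw \cite{Bra} raised the lower bound for trees to $(1+o(1))\log d/\log\log d$. Logarithmic upper bounds are also known for graphs of bounded degeneracy \cite{BM} and for disjoint unions of balanced complete bipartite graphs \cite{BLXZ}. Here we close the exponential gap for bipartite graphs, and we find the order of magnitude for every chromatic number at once.

\begin{theorem}\label{main}
Let $\cb_r$ be the class of $r$-partite graphs. There are absolute constants $c,C>0$ such that, for all integers $2\le r\le d$,
\[
c\,r\log_2^2\frac{2d}{r}\le m_{\cb_r}(d)\le C\,r\log_2^2\frac{2d}{r}.
\]
In particular, $m_\cb(d)=\Theta(\log^2d)$.
\end{theorem}

\begin{remark}
For $r>d$ every graph of maximum degree $d$ is $r$-partite, and so $m_{\cb_r}(d)=\Theta(d)$. Hence the order of $m_{\cb_r}(d)$ is now known for all $r,d\ge2$. It is $o(d)$ exactly when $r=o(d)$.
\end{remark}

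One may also let each $G_j$ have its own vertex set $V_j$. A cover of $V_1\cup\dots\cup V_m$ by independent sets, one from each graph, is then called a \emph{cooperative list coloring}. We prove the upper bound in this generality.

\begin{theorem}\label{list}
There is an absolute constant $C$ with the following property. Let $2\le r\le d$, and let $G_1,\dots,G_m$ be $r$-partite graphs of maximum degree at most $d$. If every vertex belongs to at least $Cr\log_2^2(2d/r)$ of them, then they have a cooperative list coloring.
\end{theorem}

The closest earlier work concerns list coloring, where all the $G_j$ are induced subgraphs of one graph. Alon \cite{Alo} showed that the complete $r$-partite graph with parts of size $s\ge2$ has choice number $\Theta(r\log s)$. Alon and Krivelevich \cite{AK} conjectured that bipartite graphs of maximum degree $d$ have choice number $O(\log d)$. The upper bounds in the literature have order $d/\log d$ (see \cite{BMS}), and Theorem~\ref{list} gives $O(\log^2d)$. Yu and Yu \cite{YY} recently refuted the conjecture. Using Brouwer's theorem and concentration of measure, they obtained the lower bound $\Omega(\log^2d/(\log\log d)^3)$. Our lower bound is not a statement about choice numbers, since each of our graphs has its own partition into $r$ parts.

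Theorem~\ref{list} is derived from a weighted statement. It says that in a bipartite system all vertices can simultaneously receive nearly half of their colors.

\begin{theorem}\label{weighted}
Let $0<\varepsilon\le1/10$ and $D\ge3$. Let $G_1,\dots,G_m$ be bipartite graphs with vertex sets $V_1,\dots,V_m$, such that the degrees of any one vertex in these graphs add up to at most $D$. Given weights $b_{v,j}\in[0,1]$ for $v\in V_j$, there are independent sets $I_j$ in $G_j$ such that every vertex $v$ satisfies
\[
\sum_{j\,:\,v\in I_j}b_{v,j}\ge\Bigl(\frac12-\varepsilon\Bigr)\sum_{j\,:\,v\in V_j}b_{v,j}-1000\,\varepsilon^{-4}\ln^2D.
\]
\end{theorem}

Section~\ref{sec:fields} contains the analytic tools for the lower bound. Section~\ref{sec:multi} proves the lower bound in Theorem~\ref{main}, and then deduces Theorem~\ref{list} from Theorem~\ref{weighted}. The latter is proved in Section~\ref{sec:weighted}.

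\section{Vector fields}\label{sec:fields}

We write $\abs{\cdot}$ for the Euclidean norm, $s_+$ for $\max(s,0)$, and $J\Phi$ for the Jacobian matrix of a map $\Phi$. For a matrix $A$, the sum of its singular values is $\norm A_1$ and its Hilbert--Schmidt norm is $\norm A_2$. Recall that $\norm{AB}_1\le\norm A_2\norm B_2$. The letter $C$ stands for absolute constants, which may change from line to line. We use two standard facts.

\begin{itemize}
\item \emph{Poincar\'e inequality} (Bobkov \cite{Bob}, with tensorization). If the coordinates of $X$ are independent, with log-concave densities and variances at most $s^2$, then $\operatorname{Var}\psi(X)\le Cs^2\E\abs{\nabla\psi(X)}^2$ for all Sobolev functions $\psi$.
\item \emph{Expanders} (see \cite{HLW}). Every finite set carries a graph of maximum degree at most $C$ with the following property. If a map $w$ from the set to a Euclidean space changes by at most $s$ along each edge, and has mean $\bar w$, then the mean of $\abs{w-\bar w}^2$ is at most $Cs^2$.
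\end{itemize}

The first lemma is a quantitative form of the fact that an outward pointing vector field must vanish somewhere. Its proof uses Witten's deformation of the de Rham complex \cite{Wit}. The way we apply it is inspired by the Dirac operator proof of Gromov's cube inequality by Wang, Xie and Yu \cite{WXY}.

\begin{lemma}\label{index}
Let $W(x)=\sum_{k=1}^NW_k(x_k)$, where each $W_k$ is convex, $W_k'$ is Lipschitz, and $W_k'(s)-s$ is bounded. Let $\gamma$ be the probability measure on $\R^N$ with density proportional to $e^{-W}$. For every bounded Lipschitz field $\Phi\colon\R^N\to\R^N$ there is $\psi\in H^1(\gamma)$ with $\int\psi^2\,d\gamma=1$ and
\[
\int\abs{\nabla\psi}^2\,d\gamma+\int\bigl(\abs\Phi^2+\nabla W\cdot\Phi-\norm{J\Phi}_1\bigr)\psi^2\,d\gamma\le0.
\]
\end{lemma}

\begin{proof}
On the exterior algebra of $\R^N$, let $a_k$ be multiplication by the $k$th basis vector. Put $c_k=a_k-a_k^*$ and $\hat c_k=a_k+a_k^*$. These $2N$ operators anticommute, and $c_k^2=-1$, $\hat c_k^2=1$. For a Lipschitz field $Z$, define
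\[
Q_Z=\sum_k(c_k\partial_k+Z_k\hat c_k)
\]
on the differential forms $u$ with $\abs{\nabla u}$ and $(1+\abs x)\abs u$ in $L^2(\R^N)$. This operator interchanges forms of even and odd degree. Integration by parts gives
\begin{equation}\label{square}
\int\abs{Q_Zu}^2=\int\Bigl(\abs{\nabla u}^2+\abs Z^2\abs u^2+\sum_{i,k}\partial_iZ_k\,\langle c_i\hat c_ku,u\rangle\Bigr),
\end{equation}
first for smooth compactly supported $u$, and then on the whole domain by density.

For $Z=x/2$, the square of $Q_Z$ acts on $p$-forms as the harmonic oscillator $-\Delta+\abs x^2/4-N/2+p$. So $Q_{x/2}$ is self-adjoint with compact resolvent, and its kernel is spanned by the $0$-form $e^{-\abs x^2/4}$. As a map from even forms to odd forms, it therefore has Fredholm index $1$.

Now let $Z=\nabla W/2+\Phi$. The field $Z-x/2$ is bounded, so $Q_Z$ is a relatively compact perturbation of $Q_{x/2}$ and has the same index. Hence $Q_Zu=0$ for some $u\ne0$.

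For every unit vector $\xi$, the operators $\sum\xi_ic_i$ and $\sum\xi_k\hat c_k$ are isometries. By the singular value decomposition, the sum in \eqref{square} is thus at least $-\norm{JZ}_1\abs u^2$. By convexity, $\norm{JZ}_1\le\Delta W/2+\norm{J\Phi}_1$. The function $f=\abs u$ satisfies $\abs{\nabla f}\le\abs{\nabla u}$, and so
\[
0\ge\int\Bigl(\abs{\nabla f}^2+\frac{\abs{\nabla W}^2}4f^2-\frac{\Delta W}2f^2\Bigr)+\int\bigl(\abs\Phi^2+\nabla W\cdot\Phi-\norm{J\Phi}_1\bigr)f^2.
\]
The first integral equals $\int\abs{\nabla f+f\nabla W/2}^2=\int\abs{\nabla(fe^{W/2})}^2e^{-W}$. We take for $\psi$ a suitable multiple of $fe^{W/2}$.
\end{proof}

The second lemma interpolates discrete data by a smoothed geometric median. Unlike the mean, the median is insensitive to outliers.

\begin{lemma}\label{median}
Let $(p_y)$ be finitely many nonnegative $C^1$ functions on $\R^N$ with sum $1$. Suppose that $\sum_{y:\,p_y>0}(\xi\cdot\nabla p_y)^2/p_y\le\pi^2$ everywhere, for all unit vectors $\xi$.
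\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item If $e_y$ are vectors of norm at most $1$, then $\norm{\sum_ye_y(\nabla p_y)^T}_2\le\pi$.
\item Given points $\bar w_y\in\R^m$ and $\eta>0$, there is a $C^1$ map $z\colon\R^N\to\R^m$ such that $z(x)$ is always a convex combination of the $\bar w_y$ with $p_y(x)>0$. Moreover, if $x$ and $w$ satisfy $\sum_{y:\,\abs{\bar w_y-w}\le\eta}p_y(x)\ge2/3$, then $\abs{z(x)-w}\le6\eta$ and $\norm{Jz(x)}_2\le C\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\nabla p_y=0$ wherever $p_y=0$. By the Cauchy--Schwarz inequality, the $i$th row of the matrix in (a) has squared norm at most $\pi^2\sum_yp_ye_{y,i}^2$. Summing over $i$ proves (a).

For (b), let $H(s)=\sqrt{\eta^2+\abs s^2}$. This function is $1$-Lipschitz, and its Hessian is at least $\eta^2/H^3$ times the identity. Let $z(x)$ be the unique minimizer of $\sum_yp_y(x)H(z-\bar w_y)$. It is determined by the equation
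\begin{equation}\label{stationary}
\sum_yp_y(x)\nabla H(z-\bar w_y)=0.
\end{equation}
Since $\nabla H(s)=s/H(s)$, it is a convex combination of the required kind. It is $C^1$ by the implicit function theorem.

Let $x$ and $w$ be as in the statement, and put $t=\abs{z(x)-w}$. The difference $H(z(x)-\bar w_y)-H(w-\bar w_y)$ is always at least $-t$, and it is at least $t-3\eta$ when $\abs{\bar w_y-w}\le\eta$. Minimality gives $0\ge\frac23(t-3\eta)-\frac13t$, that is, $t\le6\eta$. So points of total weight at least $2/3$ lie within $7\eta$ of $z(x)$, and the Hessian of the minimized function at $z(x)$ is at least $1/(C\eta)$ times the identity. Differentiating \eqref{stationary} and using (a), we get $\norm{Jz(x)}_2\le C\eta$.
\end{proof}

\section{Multipartite graphs}\label{sec:multi}

\begin{proof}[Proof of the lower bound on $m_{\cb_r}(d)$]
We build a graph $\Gamma$ of bounded degree that models a box of high dimension, and define the system by distances in $\Gamma$. From a cooperative coloring we shall obtain a vector field that violates Lemma~\ref{index}.

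Two positive constants $\alpha\le1$ and $\eta\le1/18$ will be fixed at the end. The constants $C$ do not depend on them. Put $K=22/\eta^2$. Let $q\ge1$ and $h\ge K$ be integers, put $\delta=K/h\le1$, and let $m$ be a positive integer with
\begin{equation}\label{mbound}
m\le\eta e^{-2K}\delta^{-2}q.
\end{equation}
We construct $m$ graphs in $\cb_{2q}$, of maximum degree at most $qC^h$, that have no cooperative coloring.

\step{Step 1: a random point and its roundings.}
Let $N=m(q+1)$, and index the coordinates of $\R^N$ by the pairs $(j,a)$ with $j\in[m]$ and $0\le a\le q$. For a large integer $T\ge h$, let
\[
W(x)=\frac12\sum_{j=1}^m\sum_{a=0}^q(\abs{x_{j,a}}-T)_+^2+\delta\sum_{j=1}^m\sum_{a=1}^qx_{j,a}.
\]
Let $X$ be a random point with the distribution $\gamma$ of Lemma~\ref{index}.

We round a real number $s$ at random as follows. If $s\in[i,i+1]\subseteq[-T,T]$ for an integer $i$, the result is $i$ with probability $\cos^2(\pi(s-i)/2)$, and $i+1$ otherwise. If $\abs s\ge T$, the result is the nearer of $\pm T$. Let $p_y(x)$ be the probability that rounding the coordinates of $x$ independently gives $y\in\{-T,\dots,T\}^N$. These functions satisfy the hypothesis of Lemma~\ref{median}. Indeed, for a single coordinate the sum in question is $\pi^2$ or $0$, and the cross terms vanish by independence.

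Let $Y$ and $Y'$ be two roundings of $X$, independent given $X$. They differ by at most $1$ in each coordinate. Given $Y$, the coordinates of $X$ are independent and have log-concave densities. Their variances are at most $C$, because each density either lives on an interval of length $2$ or has a Gaussian tail beyond $\pm T$.

For $a\ge1$, the probability $\Pr(Y_{j,a}=i)$ is proportional to $e^{-\delta i}$ up to an absolute factor. Consequently $\operatorname{Var}X_{j,a}\le C\delta^{-2}$, and we can choose $T$ so large that $\Pr(Y_{j,a}\ge T-2h)\le1/q$.

Call $a\in[q]$ \emph{$j$-leading} at $y$ if $y_{j,a}\ge y_{j,a'}-2h$ for all $a'\in[q]$. Suppose that $a$ is $j$-leading and $y_{j,a}<T-2h$. Adding $2h+1$ to $y_{j,a}$ makes it the unique maximum of $y_{j,1},\dots,y_{j,q}$, and divides the probability of $y$ by at most $Ce^{2K}$. By symmetry, $Y_{j,a}$ is the unique maximum with probability at most $1/q$. Hence
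\begin{equation}\label{leading}
\Pr(a\text{ is $j$-leading at }Y)\le Ce^{2K}/q.
\end{equation}

\step{Step 2: the graphs.}
Let $P(y,y')=\Pr(Y=y,\,Y'=y')$, and choose $M$ so that every positive value of $MP$ is at least $1$. The vertex set $V$ consists of the triples $(y,y',i)$, where $i$ is an integer with $1\le i\le\lceil MP(y,y')\rceil$. We call $y$ the \emph{position} of such a vertex, and denote by $V_y$ the set of vertices with position $y$.

To form $\Gamma$, place an expander on each $V_y$, and join $(y,y',i)$ to $(y',y,i)$ whenever $y\ne y'$. This is a replacement product, as in \cite{RVW}. The maximum degree of $\Gamma$ is at most $C$, and the positions of adjacent vertices differ by at most $1$ in each coordinate.

Define random vertices $\bv=(Y,Y',i)$ and $\bv'=(Y',Y,i)$, where $i$ is uniform in its range. They are equal or adjacent in $\Gamma$, and $(X,\bv)$ has the same distribution as $(X,\bv')$. Each vertex equals $\bv$ with probability between $1/(2M)$ and $1/M$. So, given $Y=y$, each vertex of $V_y$ has probability at most $2/\abs{V_y}$.

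The \emph{$j$-type} of a vertex with position $y$ is the pair $(s,a)$ defined as follows. The sign $s$ is $1$ if $y_{j,0}\ge0$ and $-1$ otherwise, and $a$ is the least index in $[q]$ that maximizes $y_{j,a}$. Let $\theta_j$ be the cyclic shift of the coordinates $(j,1),\dots,(j,q)$. It acts on $V$ by $\theta_j(y,y',i)=(\theta_jy,\theta_jy',i)$.

Two vertices are adjacent in $G_j$ if their $j$-types differ and some orbit of $\theta_j$ is within $\Gamma$-distance $h$ of both. The $j$-types partition $G_j$ into $2q$ independent sets. Orbits have at most $q$ elements, so the maximum degree of $G_j$ is at most $qC^h$.

\step{Step 3: few colors occur near a typical vertex.}
Assume that $(I_1,\dots,I_m)$ is a cooperative coloring. Let $\rho_j(v)$ be the minimum of $h$ and the $\Gamma$-distance from $v$ to $I_j$. We say that $j$ is \emph{active} at $v$ if $\rho_j(v)<h$, and that $v$ is \emph{crowded} if more than $\delta^{-2}$ colors are active at $v$.

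The vertices of $I_j$ within distance $h$ of the $\theta_j$-orbit of $v$ all have the same $j$-type, say $(s,a)$. If $j$ is active at $\theta_j^kv$, then $a$ is $j$-leading at the position of $\theta_j^kv$. So the number of $k\in[q]$ for which $j$ is active at $\theta_j^kv$ is at most the number of $j$-leading indices at the position of $v$.

Let $X^{(j)}$ consist of the coordinates of $X$ other than $(j,1),\dots,(j,q)$. Given $X^{(j)}$, the distribution of $\bv$ is invariant under $\theta_j$, and the distribution of $(Y_{j,1},\dots,Y_{j,q})$ is unchanged. Thus \eqref{leading} gives
\[
\Pr(j\text{ is active at }\bv\mid X^{(j)})\le Ce^{2K}/q.
\]

Let $\psi\in H^1(\gamma)$ be any function with $\E\psi^2=1$, and write $\ce=\E\abs{\nabla\psi}^2$. Here and below, functions on $\R^N$ inside expectations are evaluated at $X$. Put $\psi_j=\E(\psi\mid X^{(j)})$. From $\psi^2\le2(\psi-\psi_j)^2+2\psi_j^2$ and the Poincar\'e inequality we obtain
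\[
\E\bigl(\psi^2\,1_{j\text{ is active at }\bv}\bigr)\le C\delta^{-2}\sum_{a=1}^q\E(\partial_{j,a}\psi)^2+Ce^{2K}/q.
\]
Sum over $j$, multiply by $\delta^2$, and use \eqref{mbound}. This yields
\begin{equation}\label{crowded}
\E\bigl(\psi^2\,1_{\bv\text{ is crowded}}\bigr)\le C(\ce+\eta).
\end{equation}

\step{Step 4: a slowly varying map on $\Gamma$.}
Put $R=\eta^2h=22/\delta$. For each vertex $v$, define $t(v)>0$ and the numbers $b_j(v)$ by
\begin{equation}\label{normal}
b_j(v)=\frac h{\rho_j(v)+t(v)},\qquad\sum_{j=1}^m(b_j(v)-1)_+^2=R^2.
\end{equation}
Since $v$ is covered, some $\rho_j(v)$ is $0$. The sum therefore decreases strictly from $\infty$ to $0$ as $t(v)$ runs over $(0,h]$, and $t(v)$ is well defined. Each $\rho_j$ changes by at most $1$ along an edge of $\Gamma$. By monotonicity so does $t$, and hence $1/b_j$ changes by at most $2/h$. Note that $b_j(v)>1$ only if $j$ is active at $v$.

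Define $w\colon V\to\R^m$ as follows. If $b_j(v)\le2$, then $w_j(v)=0$. Otherwise $w_j(v)=s\ln(b_j(v)/2)$, where $s$ is the sign in the common $j$-type of the vertices of $I_j$ within distance $h$ of $v$. As $T\ge h$, we have
\begin{equation}\label{sign}
y_{j,0}\,w_j(v)\ge0\quad\text{whenever }v\in V_y\text{ and }\abs{y_{j,0}}=T.
\end{equation}

Let $uv$ be an edge of $\Gamma$. The numbers $w_j(u)$ and $w_j(v)$ cannot have opposite signs. If they differ and $b_j(u)\ge b_j(v)$, then $b_j(u)>2$ and
\[
\abs{w_j(u)-w_j(v)}\le\ln\frac{b_j(u)}{b_j(v)}\le\frac{2b_j(u)}h\le\frac{4(b_j(u)-1)}h.
\]
By \eqref{normal}, $\abs{w(u)-w(v)}^2\le32R^2/h^2$, and so
\begin{equation}\label{lip}
\abs{w(u)-w(v)}\le6\eta^2\le\eta/3.
\end{equation}

All values of $w$ lie in the convex set
\[
\ck=\Bigl\{z\in\R^m:\sum_j(e^{\abs{z_j}}-1)^2\le R^2\Bigr\}.
\]
Define a $C^1$ map $\Psi\colon\R^m\to\R^m$ by $\Psi_j(z)=\operatorname{sign}(z_j)(e^{\abs{z_j}}-1-\abs{z_j})/R$. Then
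\begin{equation}\label{psiupper}
\abs{\Psi(z)}\le1\quad\text{and}\quad\norm{J\Psi(z)}_2\le1\qquad\text{for all }z\in\ck.
\end{equation}
We also claim that
\begin{equation}\label{psilower}
\abs{\Psi(z)}\ge1/22\qquad\text{if $v$ is not crowded and }\abs{z-w(v)}\le1.
\end{equation}
Indeed, $R\abs{\Psi_j(z)}\ge e^{\abs{z_j}}/2-1\ge b_j(v)/(4e)-1$, so $b_j(v)\le11R\abs{\Psi_j(z)}+11$. The sum in \eqref{normal} has at most $\delta^{-2}$ nonzero terms. Hence $R\le11R\abs{\Psi(z)}+11/\delta$, and $11/\delta=R/2$.

\step{Step 5: the vector field.}
Let $\bar w_y\in\ck$ be the mean of $w$ over $V_y$. Call $v\in V_y$ \emph{bad} if it is crowded or if $\abs{w(v)-\bar w_y}>\eta/3$. By \eqref{lip}, the expander property and Markov's inequality,
\[
\Pr\bigl(\abs{w(\bv)-\bar w_Y}>\eta/3\bigm|Y\bigr)\le C\eta^2.
\]
We argue as in Step 3, now with $\E(\psi\mid Y)$ in place of $\psi_j$ and with the Poincar\'e inequality for $X$ given $Y$. This gives
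\[
\E\bigl(\psi^2\,1_{\abs{w(\bv)-\bar w_Y}>\eta/3}\bigr)\le C(\ce+\eta^2).
\]
Let $\beta(x)$ be the probability, given $X=x$, that $\bv$ or $\bv'$ is bad. Together with \eqref{crowded}, the last inequality shows that every $\psi$ as above satisfies
\begin{equation}\label{hardy}
\E(\beta\psi^2)\le C(\ce+\eta).
\end{equation}
The function $\beta$ is a combination of the products $p_yp_{y'}$ with constant coefficients in $[0,1]$. So it is $C^1$, and $\abs{\nabla\beta}\le2\pi$ by Lemma~\ref{median}(a).

Let $z\colon\R^N\to\ck$ be the map given by Lemma~\ref{median}(b). Suppose that $\beta(x)\le1/3$. Then for some $y$, given $X=x$ and $Y=y$, with probability at least $2/3$ neither $\bv$ nor $\bv'$ is bad. In that event $\abs{\bar w_{Y'}-\bar w_y}\le\eta$ by \eqref{lip}. Under this conditioning $Y'$ still has the distribution $(p_{y'}(x))$, so the lemma applies with $w=\bar w_y$. Moreover, $V_y$ contains a vertex $v$ that is not bad, and $\abs{z(x)-w(v)}\le7\eta\le1$. By \eqref{psilower}, we conclude that
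\begin{equation}\label{good}
\abs{\Psi(z(x))}\ge1/22\quad\text{and}\quad\norm{Jz(x)}_2\le C\eta\qquad\text{whenever }\beta(x)\le1/3.
\end{equation}

Fix a smooth function $\chi\colon[0,1]\to[0,1]$ that equals $1$ on $[0,1/6]$ and $0$ on $[1/3,1]$. Define a bounded $C^1$ field $\Phi$ on $\R^N$ by
\[
\Phi_{j,0}(x)=\alpha\,\chi(\beta(x))\,\Psi_j(z(x)),\qquad\Phi_{j,a}(x)=0\quad\text{for }a\ge1.
\]
We estimate the three terms that involve $\Phi$ in Lemma~\ref{index}.
\begin{itemize}
\item By \eqref{good}, $\abs\Phi^2\ge\alpha^2(1-6\beta)/484$.
\item The derivative $\partial_{j,0}W$ vanishes unless $\abs{x_{j,0}}>T$, and then it has the sign of $x_{j,0}$. In that case every rounding $y$ of $x$ has $y_{j,0}=T\operatorname{sign}(x_{j,0})$, so $x_{j,0}z_j(x)\ge0$ by \eqref{sign}. Hence $\nabla W\cdot\Phi\ge0$.
\item Apart from zero rows, $J\Phi=\alpha\chi(\beta)\,J\Psi\,Jz+\alpha\chi'(\beta)\,\Psi\,(\nabla\beta)^T$. The second summand has rank at most one, and it vanishes where $\beta<1/6$. By \eqref{psiupper} and \eqref{good}, $\norm{J\Phi}_1\le C\alpha(\eta+\beta)$. In particular, $\Phi$ is Lipschitz.
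\end{itemize}
Let $\psi$ be the function provided by Lemma~\ref{index}. These estimates and \eqref{hardy} give, for an absolute constant $C_1\ge1$,
\[
0\ge\ce+\frac{\alpha^2}{484}-C_1\alpha(\ce+\eta).
\]
This is false for $\alpha=1/C_1$ and $\eta=1/(500C_1^2)$. With these constants, therefore, the system has no cooperative coloring.

\step{Step 6: the parameters.}
We have found absolute constants $K$, $c_0>0$ and $C_0>1$ such that $m_{\cb_{2q}}(d)\ge c_0qh^2$ whenever $h\ge K$ and $qC_0^h\le d$. Given $2\le r\le d$, take $q=\lfloor r/2\rfloor$ and $h=\lfloor\log_{C_0}(2d/r)\rfloor$. If $h\ge K$, the lower bound follows. Otherwise $d/r$ is bounded by an absolute constant, and it is enough to note that $r-1$ copies of the complete graph on $r$ vertices have no cooperative coloring.
\end{proof}

\begin{proof}[Proof of the upper bound on $m_{\cb_r}(d)$]
We prove Theorem~\ref{list}. The number of parts will be halved repeatedly, an idea that Alon \cite{Alo} used for complete multipartite graphs. We describe the halvings by random bits, and then use Theorem~\ref{weighted} to choose the bits locally.

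Let $L=\log_2(2d/r)\ge1$ and $P=C_2L^2$, where $C_2$ is a large absolute constant. Assume that every vertex belongs to at least $4rP$ of the graphs. Let $\ell=\lceil\log_2r\rceil$, and fix a proper coloring $\sigma_j\colon V_j\to\F_2^\ell$ of each $G_j$.

A string of $\sum_{k=1}^\ell(k+1)$ bits encodes a chain of affine subspaces $\F_2^\ell=F_\ell\supset\dots\supset F_0$ with $\dim F_k=k$. The string is read in phases $k=\ell,\dots,1$. In phase $k$ we identify $F_k$ with $\F_2^k$ in a fixed way. The next $k$ bits specify a linear functional, where the zero functional is replaced by the first coordinate. One further bit selects one of its two level sets as $F_{k-1}$. If the bits are uniformly random, a given point of $F_k$ stays in $F_{k-1}$ with probability $1/2$, whatever the functional. Two given distinct points both stay with probability at most $1/4$.

A \emph{pair} is a couple $(v,j)$ with $v\in V_j$. The pairs $(u,j)$ and $(v,j)$ are \emph{adjacent} if $uv\in E(G_j)$. Put $d_k=4^k\cdot2d/r$. A string \emph{suits} the pair $(v,j)$ if $F_0=\{\sigma_j(v)\}$ and, for every $k\in[\ell]$, at most $d_k$ neighbors $u$ of $v$ in $G_j$ have $\sigma_j(u)\in F_k$. Given $F_0=\{\sigma_j(v)\}$, the expected number of such neighbors is at most $2^{k-\ell}d\le2^{-k-1}d_k$. By Markov's inequality, a random string suits $(v,j)$ with probability at least $2^{-\ell-1}\ge1/(4r)$.

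We maintain a set of \emph{live} pairs. After $i$ steps each live pair carries a prefix of $i$ bits, and adjacent live pairs carry the same prefix. The \emph{weight} of a live pair is the probability that a random completion of its prefix suits it. The weight of a vertex is the total weight of its live pairs. At the start all pairs are live, so every vertex has weight at least $P$.

Consider a step in phase $k$. First discard all pairs of weight $0$. Then, as long as some vertex has weight above $P+1$, discard one of its pairs. This does not change the minimum of $P$ and the weight of any vertex.

At most $2k^2$ bits remain to be chosen, so every live pair has weight at least $2^{-2k^2}$. Thus a vertex has at most $2^{2k^2}(P+1)$ live pairs. A live pair is adjacent to at most $d_k$ live pairs, because all of them have positive weight and determine the same $F_k$. Finally, after one more bit is appended, the weight of a pair is at most $2^{1-k}$, since the last $k-1$ phases are still to come.

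Let $H_j$ be the bipartite graph on $\{v:(v,j)\text{ is live}\}\times\{0,1\}$ in which $(u,0)$ is adjacent to $(v,1)$ when $u=v$ or $uv\in E(G_j)$. Give $(v,i)$ in $H_j$ the weight that $(v,j)$ would have after appending the bit $i$, multiplied by $2^{k-1}$. Apply Theorem~\ref{weighted} to these graphs with
\[
\varepsilon_k=\frac1{100k^3},\qquad D_k=2^{2k^2}(P+1)(d_k+1).
\]
The independent set of $H_j$ contains at most one of $(v,0)$ and $(v,1)$. If it contains $(v,i)$, append $i$ to the prefix of $(v,j)$. If it contains neither, discard $(v,j)$. Adjacent pairs that survive receive the same bit, as required.

The weight of a pair is the mean of its two possible new weights. Adding the conclusions of Theorem~\ref{weighted} for $(v,0)$ and $(v,1)$, we see that the weight of $v$ drops by at most
\[
2\varepsilon_k(P+1)+4000\cdot2^{-k}\varepsilon_k^{-4}\ln^2D_k.
\]
Phase $k$ has $k+1$ steps, and $\ln D_k\le C(k^2+L+\ln P)$. So the sum of all these losses is at most $P/4+C(L+\ln P)^2$, which is less than $P$ when $C_2$ is large enough.

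At the end, therefore, every vertex has a live pair that is suited by its own string. Let $I_j$ consist of the vertices $v$ for which $(v,j)$ is such a pair. Two vertices $u,v\in I_j$ adjacent in $G_j$ would carry the same string, and hence would satisfy $\sigma_j(u)=\sigma_j(v)$. This is impossible, so $(I_1,\dots,I_m)$ is a cooperative list coloring.
\end{proof}

\section{Weighted covers}\label{sec:weighted}

It remains to prove Theorem~\ref{weighted}. We round a fractional solution in the manner of Beck and Fiala \cite{BF}, while a spectral radius controls the conflicts. To show that the rounding never gets stuck, we average second variations, as in instability proofs for harmonic maps into spheres \cite{Leu}.

\begin{proof}[Proof of Theorem~\ref{weighted}]
Pairs and their adjacency are defined as in the preceding proof. We may delete the pairs of weight $0$. Put $\kappa=\varepsilon^2/\ln D\le1$ and $B=1000/\kappa^2$, and define on $[0,1]$ the function
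\[
g(s)=\frac{\ln D}\varepsilon\Bigl(s-\frac12+\frac\varepsilon4+\varepsilon s(1-s)\Bigr).
\]
Its derivative is positive, the ratio of any two values of $g'$ is less than $2$, and
\begin{equation}\label{g}
g(1/2-\varepsilon)\le-\tfrac12\ln D,\qquad g(0)+g(1)>0,\qquad g''\le-\kappa(g')^2.
\end{equation}

Each pair is \emph{accepted}, \emph{rejected} or \emph{undecided}. An undecided pair carries a number $x_{v,j}\in[0,1]$. The \emph{value} of a vertex $v$ is the total weight of its accepted pairs, plus the sum of $b_{v,j}x_{v,j}$ over its undecided pairs. Let $A$ be the symmetric matrix with entries
\[
A_{uv}=\sum_j\exp\bigl(g(x_{u,j})+g(x_{v,j})\bigr),
\]
where $j$ runs over the colors for which $(u,j)$ and $(v,j)$ are adjacent and undecided. At the start all pairs are undecided, with $x_{v,j}=1/2-\varepsilon$. By \eqref{g}, the row sums of $A$ are then at most $1$, and hence so is its largest eigenvalue.

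We repeat the following round while undecided pairs remain. The positive entries of $A$ define a graph on the vertices that have undecided pairs, and this graph does not depend on $x$. On each of its components, choose $x$ to minimize the largest eigenvalue of the corresponding block of $A$, subject to $0\le x_{v,j}\le1$ and to keeping the values of all vertices. Then apply one of three rules.
\begin{enumerate}[label=(\roman*),nosep]
\item Accept an undecided pair that has no undecided neighbor.
\item Reject an undecided pair with $x_{v,j}=0$.
\item If the undecided pairs of some vertex have total weight in $(0,B]$, reject all of them.
\end{enumerate}
The largest eigenvalue of $A$ never increases, and no two accepted pairs are adjacent. The value of a vertex decreases only under rule (iii), at most once, and by at most $B$. So the accepted pairs give the desired sets $I_j$, provided that in every round some rule applies.

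Suppose that no rule applies, and restrict attention to one component. Every entry of $A$ is at most $1$. Every undecided pair has an undecided neighbor, so $x_{v,j}=1$ would contradict $g(0)+g(1)>0$. Thus all $x_{v,j}$ lie in $(0,1)$. By the Perron--Frobenius theorem, the largest eigenvalue $\lambda$ of $A$ is simple and has a positive unit eigenvector $\varphi$.

Choose an ordered triple $(v,u,j)$ at random, among those for which $(v,j)$ and $(u,j)$ are adjacent and undecided, with probability
\[
\varphi_v\varphi_u\exp\bigl(g(x_{u,j})+g(x_{v,j})\bigr)/\lambda.
\]
This distribution is symmetric in $u$ and $v$, and the vertex $v$ has probability $\varphi_v^2$. Norms and inner products of functions of a vertex refer to this measure. The operator $Mf(v)=\E(f(u)\mid v)$ is a self-adjoint contraction. Let $p_{v,j}=\Pr(j\mid v)$, which is positive exactly for the undecided pairs.

Move each $x_{v,j}$ along a straight line with velocity $\xi_{v,j}/g'(x_{v,j})$, and call $\xi$ \emph{admissible} if this preserves the values of all vertices. For admissible $\xi$, minimality gives $0=\lambda'/\lambda=2\E\xi_{v,j}$. It follows that, for each $v$, the numbers $p_{v,j}$ are proportional to $b_{v,j}/g'(x_{v,j})$. So $\xi$ is admissible if and only if $\sum_jp_{v,j}\xi_{v,j}=0$ for all $v$. Also, since rule (iii) does not apply,
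\begin{equation}\label{spread}
p_{v,j}\le2/B=\tau^2,\qquad\text{where }\tau=\kappa/\sqrt{500}.
\end{equation}

The second derivative of a simple eigenvalue is
\[
\lambda''=\varphi^TA''\varphi+2(A'\varphi)^T(\lambda-A)^+(A'\varphi),
\]
where $+$ denotes the pseudoinverse. For admissible $\xi$ we have $(A'\varphi)_v=\lambda\varphi_v\zeta(v)$, where $\zeta(v)=\E(\xi_{u,j}\mid v)$. By minimality and \eqref{g},
\begin{equation}\label{second}
0\le\lambda''/\lambda\le\E(\xi_{u,j}+\xi_{v,j})^2-2\kappa\E\xi_{v,j}^2+2\langle\zeta,(1-M)^+\zeta\rangle.
\end{equation}

Let $\cf$ be the span of the eigenfunctions of $1-M$ with eigenvalue at most $\tau$. It contains the constants, so $k=\dim\cf\ge1$. Let $\sigma_j\colon V_j\to\{\pm1\}$ be a proper coloring of $G_j$. For $f=(f_1,\dots,f_m)$ in the orthogonal direct sum $\cf^m$, put
\[
\bar f(v)=\E(\sigma_j(v)f_j(v)\mid v),\qquad\tilde f(v)=\E(\sigma_j(u)f_j(u)\mid v).
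\]
Then $\xi_{v,j}=\sigma_j(v)f_j(v)-\bar f(v)$ is admissible, and $\zeta=\tilde f-M\bar f$. Consider four positive semidefinite quadratic forms on $\cf^m$:
\[
Q_0=\E f_j(v)^2,\quad Q_1=\E(f_j(u)-f_j(v))^2,\quad Q_2=\norm{\bar f}^2,\quad Q_3=\norm{\tilde f}^2.
\]
Since $\sigma_j(u)=-\sigma_j(v)$ for every triple, we have $\E(\xi_{u,j}+\xi_{v,j})^2\le2Q_1+8Q_2$. Moreover, $\E\xi_{v,j}^2=Q_0-Q_2$ and $\norm\zeta^2\le2Q_2+2Q_3$.

The condition $\zeta\perp\cf$ defines a subspace of $\cf^m$ of codimension at most $k$. On this subspace $\langle\zeta,(1-M)^+\zeta\rangle\le\norm\zeta^2/\tau$, and \eqref{second} gives
\begin{equation}\label{forms}
2\kappa Q_0\le2Q_1+10Q_2+\frac4\tau(Q_2+Q_3).
\end{equation}

We now compare traces. Let $e\in\cf$ be a unit eigenfunction, and consider the $m$ vectors of $\cf^m$ that have $e$ in one place and $0$ elsewhere. Over these vectors, $Q_0$ sums to $1$, and $Q_1$ sums to $\E(e(u)-e(v))^2\le2\tau$. The forms $Q_2$ and $Q_3$ sum to
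\[
\sum_{v,j}\varphi_v^2\,p_{v,j}^2\,e(v)^2\qquad\text{and}\qquad\sum_{v,j}\varphi_v^2\,p_{v,j}^2\,\bigl(\E(e(u)\mid v,j)\bigr)^2,
\]
respectively. Both are at most $\tau^2$, by \eqref{spread} and Jensen's inequality. So on $\cf^m$ the trace of $Q_0$ is $k$, and the traces of $Q_1,Q_2,Q_3$ are at most $2\tau k$, $\tau^2k$ and $\tau^2k$.

Passing to a subspace does not increase these traces. By \eqref{spread}, $Q_0(f)\le\tau^2\sum_j\norm{f_j}^2$, so the trace of $Q_0$ on our subspace is at least $k-\tau^2k$. Taking traces in \eqref{forms}, we obtain
\[
\kappa\le2\kappa(1-\tau^2)\le12\tau+10\tau^2\le22\tau.
\]
This contradicts $\tau=\kappa/\sqrt{500}<\kappa/22$.
\end{proof}

\begin{remark}
The two constants that we obtain in Theorem~\ref{main} are far apart. We do not know whether $m_\cb(d)/\ln^2d$ tends to a limit.
\end{remark}

\end{document}
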